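\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Gb}{\mathbb{G}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\Wb}{\mathbb{W}}
\newcommand{\Xb}{\mathbb{X}}
\newcommand{\Mb}{\mathbb{M}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wA}{\widetilde{\mathsf{A}}}
\newcommand{\DM}{\mathsf{DM}}
\newcommand{\Cam}{\mathsf{Cam}}
\newcommand{\Hig}{\mathsf{Hig}}
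\newcommand{\mot}{\mathsf{M}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cone}{cone}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{construction}[definition]{Construction}
\newtheorem{situation}[definition]{Situation}
\newtheorem{rmk}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\begin{document}
\title{Geometric stabilisation via localisation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Geometric Stabilisation is a localisation theorem for the action of the cocharacter lattice on Hitchin fibres. A canonical correspondence identifies the \'etale motives of the Hitchin fibrations of a quasi-split group $G$ and of an endoscopic group $H$, once one inverts $1-e^{\alpha^\vee}$ for the roots $\alpha$ of $G$ which are not roots of $H$. This holds with integral coefficients, for every twisting line bundle, and over the generically regular semisimple locus, with no anisotropy assumption and no truncation. The localisation is the best possible one. The proof takes place over the moduli space of abstract cameral covers, and uses a base change theorem for the non-proper Hitchin map.
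\end{abstract}

\tableofcontents

\section{Introduction}

Ng\^o's proof of the Fundamental Lemma \cite{Ngo} passes through the Geometric Stabilisation Theorem. It compares the $\kappa$-isotypical cohomology of an anisotropic Hitchin fibre for a quasi-split group $G$ with the stable cohomology of the matching fibre for an endoscopic group $H$. Groechenig, Wyss and Ziegler \cite[Theorem 1.1]{GWZ} used $p$-adic integration to reprove its numerical form
\begin{equation}\label{eq:GS}
\#^{\kappa}\,\Mb_{G,a}(\mathbb{F}_q)=q^{r}\,\#^{stab}\,\Mb_{H,a}(\mathbb{F}_q),
\end{equation}
for a twisting line bundle $D$ of even and sufficiently large degree.

Several refinements are known. Yun \cite{Yun} used a correspondence due to Ng\^o to obtain an isomorphism of $\Qlb$-complexes over the $\delta$-regular part of the anisotropic locus. Forey--Loeser--Wyss \cite{FLW} lifted \eqref{eq:GS} to a Grothendieck ring of rational motives, and asked for a non-virtual form of their results. For stable $\mathrm{SL}_n$-Higgs bundles of coprime degree there is an isomorphism of complexes by Maulik--Shen \cite{MS}, and one of absolute rational motives by Hoskins--Pepin Lehalleur \cite{HPL}. For general groups, the extensions beyond the anisotropic locus by Chaudouard--Laumon \cite{CL}, Halleck-Dub\'e \cite{HD} and Gratien--Pig\'e \cite{GP} concern a proper truncation of the Hitchin fibration. All these results have coefficients of characteristic zero and bound $\deg D$ from below.

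In this article we prove a version for the untruncated fibration, with integral motivic coefficients and arbitrary $D$. Its shape is taken from a theorem of Goresky--Kottwitz--MacPherson \cite{GKM} on unramified affine Springer fibres, which they proved under a purity hypothesis.

\subsubsection*{Statement of the main results}

Let $X$ be a smooth, projective, geometrically connected curve over a perfect field $k$ of characteristic $p\geq 0$, and let $\infty\in X(k)$. Let $G/X$ be a quasi-split form of a split reductive group $\Gb$, defined by a torsor under a finite group $\Theta$. As in \cite{GWZ}, this torsor is trivialised at $\infty$ and $|\Wb\rtimes\Theta|$ is invertible in $k$, where $\Wb$ is the Weyl group. Let $H$ be an endoscopic group, also trivialised at $\infty$. More generally, $H$ may be attached to any subsystem $\Phi_H$ of the root system $\Phi$ (Situation \ref{sit:H}). Writing $\Xb$ for the cocharacter lattice, we put
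\[
R=\Zb[\Xb],\qquad \Delta=\prod_{\alpha\in\Phi^+\setminus\Phi_H}(1-e^{\alpha^\vee})\in R .
\]

Let $D$ be any line bundle on $X$. The scheme $\wA_G$ classifies points of the Hitchin base which are regular semisimple at $\infty$, together with a point of the cameral curve above $\infty$. We do not require anisotropy, so the Hitchin map $f_G\colon\Mb_G\to\wA_G$ is in general neither separated nor of finite type. Let $f_H\colon \Mb_H\to\wA_H$ be the Hitchin map of $H$ over the locus which is $G$-regular at $\infty$. There is a closed immersion $\nu\colon\wA_H\to\wA_G$, and $\Xb$ acts on both fibrations by Hecke modifications at $\infty$.

The regular loci of $\Mb_G$ and $\Mb_H$ are torsors under the respective Pryms. We denote by $f_H^\tau\colon\Mb_H^\tau\to\wA_H$ the twist of $\Mb_H$ whose regular locus is the push-out of that of $\Mb_G$ (Construction \ref{con:W}). It is isomorphic to $\Mb_H$ \'etale-locally on the base, and globally if $D$ has a square root.

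\begin{theorem}[see Theorem \ref{thm:main}]\label{thm:intro}
Let $r=|\Phi^+\setminus\Phi_H|\deg D$. There is a canonical $R$-linear morphism
\[
f^\tau_{H,!}\,\Zb(-r)[-2r]\longrightarrow \nu^*f_{G,!}\,\Zb
\]
of \'etale motives on $\wA_H$, which becomes an isomorphism after inverting $\Delta$.
\end{theorem}

The theorem can be realised in rational Voevodsky motives, in integral Betti cohomology if $k\subset\mathbb{C}$, and in $\Zb_\ell$-cohomology for every $\ell\neq p$, including the primes dividing $|\Wb|$. For a character $\kappa\colon\Xb\to\Qlb^\times$, of finite or infinite order, we denote localisation at $\kappa$ by a subscript, and write $stab$ for $\kappa=1$.

\begin{corollary}\label{cor:kappa}
Let $H$ be an endoscopic group attached to $\kappa$, and let $a\in\wA_H(k)$. There is an isomorphism
\[
H^*_c(\Mb_{G,a,\bar k},\Qlb)_\kappa\simeq H_c^{*-2r}(\Mb_{H,a,\bar k},\Qlb)_{stab}(-r),
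\]
which is Galois-equivariant if $D$ has a square root. If $k=\mathbb{F}_q$ and $a$ is anisotropic, then \eqref{eq:GS} holds up to a root of unity, which is $1$ if $D$ has a square root.
\end{corollary}

Unramified affine Springer fibres occur among the fibres of our universal family. We thus obtain the localisation isomorphism of \cite{GKM} integrally and without the purity hypothesis.

\begin{corollary}\label{cor:GKM}
Let $k$ be algebraically closed, and let $\gamma$ be a generically regular $k[[t]]$-point of the split Cartan subalgebra. Let $Y_{G,\gamma}$ and $Y_{H,\gamma}$ be its affine Springer fibres for the split groups, and let $r=\sum_{\alpha\in\Phi^+\setminus\Phi_H}\mathrm{val}\,\alpha(\gamma)$. Then for every $\ell\ne p$,
\[
H_{*-2r}(Y_{H,\gamma},\Zb_\ell(r))[\Delta^{-1}]\simeq H_*(Y_{G,\gamma},\Zb_\ell)[\Delta^{-1}].
\]
\end{corollary}

\begin{rmk}
The open set $\{\Delta\neq0\}\subset\Spec R$ cannot be enlarged (away from $p$, which is invertible in \'etale motives). Suppose that one positive root $\alpha\notin\Phi_H$ has valuation $1$ on $\gamma$, and all the others have valuation $0$. Then $r=1$, and $Y_{G,\gamma}$ is a union of chains of projective lines with $H_0=\Zb_\ell[\Xb]/(1-e^{\alpha^\vee})$. The left hand side vanishes in degree $0$.
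\end{rmk}

We do not treat non-reduced cameral curves or characteristics dividing $|\Wb\rtimes\Theta|$. Our integral statements concern \'etale motives, and make no claim about torsion in Chow groups.

\subsubsection*{Structure of the proof}

For small $D$ the stack $\Mb_G$ can be singular. In Section \ref{sec:higgs} we show that the Hitchin fibrations for all $D$ are pulled back from a single fibration over the space of abstract cameral covers of Donagi--Gaitsgory \cite{DG}. Its total space is smooth, and it satisfies Ng\^o's inequality $\mathrm{codim}\geq\delta$ everywhere, also when $p>0$.

In Section \ref{sec:bc} we show that $f_{G,!}\,\omega$ commutes with exceptional restriction, as if $f_G$ were proper. This adapts Gaitsgory's contractibility of spaces of rational maps \cite{Gai} to non-split tori.

The theorem is proved in Section \ref{sec:proof}. At a generic point of the support of the cone, stalk and costalk agree. Playing them against each other is the argument of Goresky--MacPherson recalled in \cite[\S7.3]{Ngo}. We descend this identity to a product of affine Springer fibres, of dimension $\delta$. There the stalk lies in degrees $\le 2\delta$ and the costalk in degrees $\geq 2\,\mathrm{codim}$, and the borderline case is explicit. The descent replaces the Decomposition Theorem and Ng\^o's freeness theorem. It rests on a form of Nakayama's lemma, proved in Section \ref{sec:mot}.

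\section{Motives and coinvariants}\label{sec:mot}

\subsection{Conventions}

We write $\DM(S,\Lambda)$ for the $\infty$-category of \'etale motives \cite{Ayoub,CD}. With its six operations, it extends to algebraic stacks locally of finite type over a field \cite{LZ}, \cite[Appendix A]{Khan}. The unit is $\one$, the dualising object is $\omega$, and $N\{n\}=N(n)[2n]$. Over a field, $\mot(Y)$ is the homological motive of $Y$, and $R\Gamma(Y,-)$ denotes motivic push-forward to the field.

Universal homeomorphisms induce equivalences, and vanishing can be tested at geometric points. If $\Lambda$ is a field of positive characteristic $\ell\ne p$, then $\DM(S,\Lambda)$ is the derived category of \'etale sheaves. If $\ell=p>0$, it is zero.

Let $Y$ have dimension $n$, and let $Y^\circ\subset Y$ be a smooth open substack of pure dimension $n$ whose complement has smaller dimension. For a local system $\Lc$, restriction gives
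\begin{equation}\label{eq:top}
\Hom(\one\{n\},\omega_Y\otimes\Lc)=H^0(Y^\circ,\Lc).
\end{equation}
This follows by stratifying the complement, since motivic cohomology of negative weight vanishes in degrees $\leq 0$. In particular, reduced equidimensional stacks have fundamental classes. If $\Lambda\supset\mathbb{Q}$ and $Y$ is a separated Deligne--Mumford stack of finite type, the same argument shows that \eqref{eq:top} computes the whole of $\RHom$.

\subsection{Two vanishing criteria}

Let $K$ be an algebraically closed extension of $k$. Let $\Lambda$ be a field whose characteristic $\ell$ is zero or different from $p$. For a smooth commutative $K$-group $P$, descent identifies $\DM(BP,\Lambda)$ with modules over the Pontryagin algebra $\mot(P)$. If $\kappa$ is a character of $\pi_0(P)$, we write $N\otimes_P\kappa$ for the derived $\kappa$-coinvariants of $N$. This applies in particular to discrete groups.

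\begin{lemma}\label{lem:nak}
Let $\Gamma\to P(K)$ be a homomorphism from a finitely generated abelian group. If $\ell=0$, assume that $\Gamma\to\pi_0(P)$ is onto. If $\ell>0$, assume that its cokernel is a finite $\ell$-group and that $\Gamma$ has no $\ell$-torsion. Let $N\in\DM(BP,\Lambda)$.
\begin{enumerate}[(a)]
\item If a character $\kappa$ of $\Gamma$ is non-trivial on $\ker(\Gamma\to\pi_0(P))$, then $N\otimes_\Gamma\kappa=0$.
\item If $\kappa$ is a character of $\pi_0(P)$, then $N\otimes_\Gamma\kappa=0$ if and only if $N\otimes_P\kappa=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call an augmented commutative algebra $B$ \emph{unipotent} if it is a finite iterated extension of $B$-modules restricted from $\one$. In that case $-\otimes_B\one$ is conservative. By the Postnikov filtration, a connective dg algebra with finite-dimensional homology is unipotent if its $H_0$ is local with residue field $\Lambda$.

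The algebra $\mot(P^\circ)$ is unipotent. For $\ell>0$ this follows from the last remark. For $\ell=0$ we use the theorem of \cite{AEH} that $\mot(P^\circ)$ is the symmetric algebra on a motive $\mot_1(P^\circ)$ whose high symmetric powers vanish.

Hence a point of $P^\circ(K)$ acts unipotently on every module. An element $\lambda\in\Gamma$ acts on $N\otimes_\Gamma\kappa$ by the scalar $\kappa(\lambda)$, and (a) follows.

In (b) we may twist $N$ and assume $\kappa=1$. Then $N\otimes_P\one$ is obtained from $N\otimes_\Gamma\one$ by applying first $-\otimes_{\mot(P^\circ)}\one$ and then $-\otimes_B\one$, where $B=\Lambda[\pi_0(P)]\otimes^L_{\Lambda[\Gamma]}\Lambda$. By the assumptions on $\Gamma$, the algebra $B$ has finite-dimensional homology and local $H_0$. So both functors are conservative.
\end{proof}

Suppose now that $\ell=0$. Let $\DM_{\le n}\subset\DM(K,\Lambda)$ be the thick subcategory generated by the motives of smooth projective varieties of dimension $\le n$. By de Jong's alterations it contains $R\Gamma(Y,\omega)$ for all varieties $Y$ of dimension $\le n$. If $N\in\DM_{\le n}$, then $N\{1\}\in\DM_{\le n+1}$, and $N^\vee\{n\}$ is effective by Poincar\'e duality. The next lemma is a standard use of the slice filtration \cite{HK}.

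\begin{lemma}\label{lem:slice}
Let $N\in\DM_{\le n}$. If $N\{-n\}$ is effective and $\RHom(\one\{n\},N)=0$, then $N=0$. If $N\{-n-1\}$ is effective, then $N=0$.
\end{lemma}

\begin{proof}
Let $s_n$ be right adjoint to the inclusion of the localising subcategory generated by the $\mot(S)\{n\}$ with $S$ smooth. For $V$ connected, smooth and projective, $\RHom(\mot(S)\{n\},\mot(V))$ is the motivic cohomology of $S\times V$ in weight $\dim V-n$. It vanishes if $\dim V<n$, and equals $\Lambda^{\pi_0(S)}$ if $\dim V=n$. Accordingly $s_n\mot(V)$ is $0$ or $\one\{n\}$. In the first assertion, $N=s_nN$ therefore lies in the thick subcategory generated by $\one\{n\}$, and so vanishes. In the second, $N=s_{n+1}N=0$.
\end{proof}

\section{Higgs bundles and abstract cameral covers}\label{sec:higgs}

\begin{situation}\label{sit:G}
Let $k$, $X$ and $\infty$ be as in the introduction.
\begin{enumerate}[(a)]
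\item Let $\Gb$ be a pinned split reductive group with torus $\Tb$, and let $\bg\supset\bt$ be the Lie algebras. We put $\Xb=\Xb_*(\Tb)$ and $\bc=\bt/\Wb$.
\item Let $\Theta$ be a finite group of pinned automorphisms. The order of $\Wb'=\Wb\rtimes\Theta$ is invertible in $k$.
\item Let $\rho$ be a $\Theta$-torsor on $X$ with a $k$-point above $\infty$, and let $G$ be the twist of $\Gb$ by $\rho$.
\end{enumerate}
\end{situation}

\subsection{The universal Hitchin system}

The stack $\Cam$ below is that of \cite{DG}, where regular Higgs bundles over it are studied. We need the non-regular ones as well.

\begin{construction}\label{con:cam}
For a point $x$ of $\bc$, let $C_x$ be the fibre of $\bt\to\bc$. Let $\Gc\rightrightarrows\bc$ be the groupoid of $\Wb$-equivariant isomorphisms $C_x\simeq C_{x'}$. Equivariant maps $C_x\to\bt$ form a vector bundle $\bj$ on $\bc$, with sections $(k[\bt]\otimes\bt)^{\Wb}$. Such a map factors through a unique $C_{x'}$, and being an isomorphism onto it is an open condition. So $\Gc$ is open in $\bj$, and is a smooth groupoid. It acts on $\bt$, commuting with $\Wb$.

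The restriction map $(k[\bg]\otimes\bg)^{\Gb}\to(k[\bt]\otimes\bt)^{\Wb}$ is bijective. It is injective since $\Gb\cdot\bt$ is dense. It is surjective since, by Solomon's theorem \cite{Sol}, the target is generated by the gradients of invariants for a non-degenerate invariant form. Evaluation of covariants thus gives a $\Gb$-equivariant map $\Gc\times_\bc\bg\to\bg$. This is an action, because the axioms hold over the dense regular semisimple locus.

We denote by $\Hig_G\to\Cam$ the twist by $\rho$ of $[\bg/(\Gb\times\Gc)]\to[\bc/\Gc]$. Both are smooth stacks over $X$.
\end{construction}

\begin{definition}
Let $\Ac$ classify sections $a$ of $\Cam\to X$ whose cameral cover $C_a\to X$ is \'etale over $\infty$, together with a point of $C_a$ above $\infty$. From now on $f_G\colon\Mb_G\to\Ac$ denotes the stack of lifts of $a$ to $\Hig_G$. We call its objects \emph{Higgs bundles}.
\end{definition}

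A Higgs bundle is thus a $G$-torsor with a section of an associated affine $X$-scheme. Homotheties of $\bt$ are arrows of $\Gc$, and act on $\bg$ by the same homotheties. Hence every line bundle $D$ gives a map $\wA_G\to\Ac$, along which $\Mb_G$ pulls back to the usual stack of $D$-twisted Higgs bundles.

Let $U\subset X\times\Ac$ be the complement of the discriminant divisor. Over $U$, the cover $C\times_X\rho$ is a $\Wb'$-torsor trivialised at $\infty$. For a geometric point $a$ we write $m_a\colon\pi_1(U_a,\infty)\to\Wb'$ for its monodromy.

\begin{lemma}\label{lem:smooth}
The stack $\Mb_G$ is smooth, and $\Ac$ is a smooth algebraic space. The dimension of $\Ac$ at $a$ is the degree of the discriminant of $a$.
\end{lemma}

\begin{proof}
Both stacks are algebraic and locally of finite type by \cite{HR}. A pointed cameral cover has no automorphisms, as one sees over $U$. Over the regular semisimple locus, $\Cam$ and $\Hig_G$ are gerbes over $X$. The pullback of the relative tangent complex along one of our sections therefore lies in degrees $[-1,0]$ and has torsion $\mathcal{H}^0$. Its $H^1$ on $X$ vanishes, so deformations are unobstructed.

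The tangent complex of $[\bc/\Gc]$ is $\bj\to T_\bc$. On $\bt$ it factors as $\bj\to T_\bt\to T_\bc$, and each factor has determinant $\prod_{\alpha>0}\alpha$ up to a unit. Hence the length of its cokernel along $a$ is the degree of the discriminant.
\end{proof}

\subsection{The Prym and the product formula}

The regular centraliser $J$ is defined in terms of the cameral cover \cite[\S2.4]{Ngo}, so it descends to $\Cam$. Its action on Higgs bundles descends too, by density of the regular semisimple locus. Over $U$ it is the twist of $\Tb$ by the above $\Wb'$-torsor, and Higgs bundles on $U$ form a $J$-gerbe.

At $\infty$ a Higgs bundle reduces to a $\Tb$-torsor. A trivialisation of this torsor is called a \emph{framing}. Let $M_G\to\Mb_G$ be the $\Tb$-torsor of framed Higgs bundles. It is acted on by the smooth group space $P=P_G\to\Ac$ of $J$-torsors trivialised at $\infty$.

Fix a uniformiser $z$ at $\infty$. Changing the trivialisation, and gluing trivial torsors by $\lambda(z)$, defines a homomorphism $\Tb\times\Xb\to P$. We have $\Mb_G=[M_G/\Tb]$, and $\Xb$ acts by Hecke modifications.

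Let $a$ be a point of $\Ac$ over an algebraically closed field, and let $v\in X$, with complete local ring $\Oo_v\subset F_v$. We use the following notation.
\begin{itemize}
\item $d_v$ is the valuation of the discriminant, $w_v\in\Wb$ is the local monodromy, and $c_v=\dim\bt-\dim\bt^{w_v}$.
\item $\bj_v\subset\bj_v^\flat$ are the modules of equivariant maps to $\bt$ from $C_a\times_X\Spec\Oo_v$ and from its normalisation. We put $\delta_v=\mathrm{length}(\bj_v^\flat/\bj_v)$ and $\delta(a)=\sum_v\delta_v$.
\item $Y_{G,v}$ is the reduced affine Springer fibre, and $Q_v$ is the reduced group $J(F_v)/J(\Oo_v)$.
\end{itemize}

\begin{proposition}[Kazhdan--Lusztig, Bezrukavnikov, Ng\^o, Bouthier--\v{C}esnavi\v{c}ius]\label{prop:facts}\hfill
\begin{enumerate}[(a)]
\item The fibre $M_{G,a}$ is an algebraic space. Its regular locus is dense and is a $P_a$-torsor.
\item The map $\Xb\to\pi_0(P_a)$ is onto. Let $\kappa$ be a field-valued character of $\Xb$ which factors through $\pi_0(P_a)$. Then the image of $m_a$ fixes $\kappa$, and every $w_v$ lies in $\Wb_\kappa=\langle s_\alpha\mid\kappa(\alpha^\vee)=1\rangle$.
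\item We have $d_v=2\delta_v+c_v$. The scheme $Y_{G,v}$ is locally of finite type, with projective irreducible components of dimension $\delta_v$. Its regular locus is a dense $Q_v$-torsor. The group $\pi_0(Q_v)$ is finitely generated, and the order of its torsion is invertible in $k$.
\item Fix a regular point of $M_{G,a}$ and a fin0ite set $\Sigma\subset X\setminus\infty$ containing the discriminant. Put $Y_G=\prod_{v\in\Sigma}Y_{G,v}$ and $Q=\prod_{v\in\Sigma} Q_v$. Gluing defines a universal homeomorphism $P_a\times^QY_G\to M_{G,a}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assertion (c) is local; see \cite{KL}, \cite{Bez} and \cite[\S3]{Ngo}. Suppose that $a$ comes from a line bundle with a square root. Then (a) and (b) are contained in \cite[\S\S4.3, 4.10, 4.11, 4.16, 5.5]{Ngo}, and (d) is the product formula of \cite[\S4.15]{Ngo} in the generality of \cite[\S4.3]{BC}.

In general, take a sufficiently ample square $D$. There is an equivariant map $C_a\to\mathfrak{t}_D$ to the twisted Cartan bundle which is an embedding near $\Sigma\cup\{\infty\}$. It defines a point $b\in\wA_G$, such that the moduli problems for $a$ and $b$ agree away from a finite set $\Sigma'$ disjoint from $\Sigma\cup\{\infty\}$. On the formal disc at $v\in\Sigma'$, Higgs bundles for $a$ are $\Tb$-torsors, while regular Higgs bundles for $b$ are $J_b$-torsors. Gluing identifies $P_a$ with the quotient of $P_b$ by the connected group $\prod_{v\in\Sigma'}\Tb(\Oo_v)/J_b(\Oo_v)$. Likewise, $M_{G,a}$ is the quotient by this group of the locus in $M_{G,b}$ which is regular along $\Sigma'$. So the assertions for $a$ follow from those for $b$.
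\end{proof}

\begin{rmk}
The reference \cite{Ngo} assumes that $p$ exceeds twice the Coxeter number. We use its structural results in characteristic zero as in \cite{FLW}, and under hypothesis \ref{sit:G}(b) as in \cite{GWZ}. Our own arguments impose no further condition on $p$.
\end{rmk}

\subsection{The codimension estimate}

The following count is modelled on the local calculation of \cite{GKM2}; compare \cite[\S5.7]{Ngo}.

\begin{proposition}\label{prop:delta}
Let $k$ be algebraically closed, and let $a$ be a geometric point above a point of codimension $c$ of $\Ac$. Then $c\geq\delta(a)$. If equality holds, then at every $v$ we have $w_v=1$ or $d_v=1$.
\end{proposition}

\begin{proof}
Let $Z$ be a dense open subset of the closure of the point, on which the number $n$ of branch points and their invariants $(d_v,c_v)$ are constant. The discriminant divisors of points of $Z$ form a family of dimension $\le n$. Fix one of them. By tameness, only finitely many pointed $\Wb'$-torsors occur on its complement. Fix one of these too. This fixes the normalised cover and the modules $\bj_v^\flat$, and cuts out a subset $Z'\subset Z$.

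A cover in $Z'$ is recovered from its normalisation by replacing the algebra of functions over each $v$ with the $\Oo_v$-subalgebra generated by the coordinates of some $\gamma_v\in\bj^\flat_v$. The elements which give the same subalgebra form a subset of the lattice $\bj_v$ defined by an open condition modulo the maximal ideal. This lattice has colength $\delta_v$. We may therefore take $\gamma_v$ in a fixed finite-dimensional subspace $V_v\subset\bj_v^\flat$ which surjects onto jets of sufficiently high order.

Let $V'_v\subset V_v$ be the locus where the discriminant has valuation $d_v$, and let $e_v$ be its codimension. Formal gluing gives a morphism $\prod V'_v\to\Ac$ whose image contains $Z'$. By the above, its fibres have dimension $\geq\sum(\dim V_v-\delta_v)$ at every point. Thus $\dim Z'\le\sum(\delta_v-e_v)$. Summing over the branch points and using Lemma \ref{lem:smooth}, we get
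\[
c\geq\sum_v(d_v-1-\delta_v+e_v)=\delta(a)+\sum_v(c_v+e_v-1).
\]
If $c_v=0$, then $w_v=1$ and a general element of $V_v$ has invertible discriminant, so $e_v\geq1$. Hence every summand is non-negative. If a summand with $w_v\neq1$ vanishes, then $w_v$ is a reflection and $e_v=0$. For a reflection, the discriminant of a general element of $\bj_v^\flat$ has valuation $1$.
\end{proof}

\subsection{Endoscopy}

\begin{situation}\label{sit:H}
Let $\Phi_H\subset\Phi$ be a subset stable under its own reflections. Let $\Hb$ be the pinned group with torus $\Tb$, roots $\Phi_H$ and the corresponding coroots. The stabiliser of $\Phi_H$ in $\Wb'$ is $\Wb_H'=\Wb_H\rtimes\Theta_H$, where $\Theta_H$ is the stabiliser of $\Phi_H\cap\Phi^+$. Let $\rho_H$ be a $\Theta_H$-torsor with a $k$-point above $\infty$ which induces the pointed torsor $\rho$. Let $H$ be the twist of $\Hb$ by $\rho_H$.

The group $H$ is \emph{endoscopic, attached to $\kappa$}, if $\Phi_H=\{\alpha\mid\kappa(\alpha^\vee)=1\}$ and the monodromy of $\rho_H$ fixes $\kappa$.
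\end{situation}

The groupoid $\Gc$ acts on $\bt/\Wb_H$. Let $\Cam^H$ be the twist of the quotient by $\rho_H$. It is finite and flat over $\Cam$, with ramification divisor the \emph{resultant} $\prod_{\alpha\in\Phi^+\setminus\Phi_H}\alpha$. Let $\Ac_H$ classify lifts of $a\in\Ac$ to $\Cam^H$ which pass through the point above $\infty$ given by the markings. As $\Cam^H\to\Cam$ is \'etale at that point, a lift is unique if it exists. So $\nu\colon\Ac_H\to\Ac$ is a finite monomorphism, that is, a closed immersion. Since $X$ is normal, a geometric point $a$ lies in $\Ac_H$ if and only if
\begin{equation}\label{eq:inAH}
m_a(\sigma)\Wb_H=\rho_H(\sigma)\Wb_H\quad\text{for all }\sigma\in\pi_1(U_a,\infty).
\end{equation}

The cover $\bt\to\bt/\Wb_H$ defines a smooth map from $\Cam^H$ to the stack of cameral covers for $H$. Pulling back $\Hig_H$, we obtain $\Mb_H$, $M_H$ and $P_H$ over $\Ac_H$. The proof of Lemma \ref{lem:smooth} shows that $\Ac_H$ and $\Mb_H$ are smooth. It also shows that the codimension of $\Ac_H$ in $\Ac$ is the degree $r$ of the resultant. On $\wA_H$ this degree is $|\Phi^+\setminus\Phi_H|\deg D$.

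Restriction to the $H$-cameral cover gives a homomorphism $J_G\to J_H$, which is an isomorphism away from the resultant \cite[\S2.5]{Ngo}. It induces a smooth surjection $\nu^*P\to P_H$. On fibres, the kernel is the affine group $\prod_vJ_H(\Oo_v)/J_G(\Oo_v)$, of dimension $r$ \cite[\S4.17]{Ngo}. This is also the kernel of the local surjection $Q\to Q_H$.

The next lemma is the only place where $\Delta$ enters.

\begin{lemma}\label{lem:spec}
Let $\kappa$ be a field-valued character of $\Xb$ with $\kappa(\Delta)\neq0$. If $\kappa$ factors through $\pi_0(P_a)$ and $a$ specialises to a point $a_0\in\Ac_H$, then $a\in\Ac_H$.
\end{lemma}

\begin{proof}
Realise the specialisation over a strictly henselian discrete valuation ring $\Oo$, and let $m\colon\pi_1(U_\Oo,\infty)\to\Wb'$ be the monodromy. As $U_\Oo$ is normal and has the section $\infty$, the group $\pi_1(U_a,\infty)$ surjects onto $\pi_1(U_\Oo,\infty)$. By Proposition \ref{prop:facts}(b), the image of $m$ normalises $\Wb_\kappa$, and $m$ modulo $\Wb_\kappa$ is unramified on the generic fibre of $X_\Oo$. By Zariski--Nagata purity, it factors through $\pi_1(X_\Oo,\infty)$.

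The hypothesis $\kappa(\Delta)\neq0$ implies $\Wb_\kappa\subset\Wb_H$. Thus the cosets $m(\sigma)\Wb_H$ and $\rho_H(\sigma)\Wb_H$ depend only on the image of $\sigma$ in $\pi_1(X_\Oo,\infty)$. They agree on $\pi_1(U_{a_0},\infty)$, which surjects onto that group. So $a$ satisfies \eqref{eq:inAH}.
\end{proof}

\section{Base change for the Hitchin map}\label{sec:bc}

In this section $k$ is algebraically closed and the coefficient ring $\Lambda$ is a field. We pull back the Hitchin system to a finite type $k$-scheme $A\to\Ac$. Everything applies equally to $H$.

\begin{proposition}\label{prop:bc}
Let $i\colon Z\to A$ be a closed immersion, and let $f$ be the structure map of $\Mb_G$ or of $M_G$. Then $f_!i^!\omega\to i^!f_!\omega$ is an isomorphism.
\end{proposition}

We will replace $\Mb_G$ by a colimit of proper schemes, up to $\Ab^1$-homotopy. The assertion is \'etale-local, so we fix a regular section $\epsilon\in\Mb_G(A)$.

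For an $A$-scheme $S$, a \emph{generic} section or isomorphism is one defined on an open subset of $X_S$ which is dense in every fibre, taken up to shrinking. Let $\Xc(S)$ be the set of Higgs bundles in $\Mb_G(S)$ endowed with a generic isomorphism to $\epsilon$. A $\Wb'$-lattice defines a torus $T$ on $U$, and we let $\mathbf{G}_T(S)$ be its group of generic sections.

A \emph{test ring} is a valuation ring $\Vc$ over $A$ with algebraically closed fraction field $K$. Test rings give enough points of the h-topology \cite{GK}. Let $\Oo_\xi$ be the local ring of $X_\Vc$ at the generic point of the closed fibre. It is a valuation ring, and $\mathbf{G}_T(\Vc)=T(\Oo_\xi)$.

\begin{lemma}\label{lem:H1}
We have $H^1(\Oo_\xi,T)=0$ for every torus $T$.
\end{lemma}

\begin{proof}
This group injects into $H^1(K(X),T)$ by \cite{Guo}. The latter vanishes by Tsen's theorem \cite[X.7]{Serre}.
\end{proof}

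\begin{lemma}\label{lem:charts}
There is a Zariski-local epimorphism $E\to\Xc$, such that every term of its \v{C}ech nerve is a disjoint union of proper $A$-schemes. In particular $\Xc(\Vc)\to\Xc(K)$ is onto for every test ring.
\end{lemma}

\begin{proof}
Consider a section of an affine finite type $X_S$-scheme, defined away from a relative effective divisor. It extends across the divisor if and only if its polar part vanishes, which is a closed condition on $S$.

Modifications of the $G$-torsor of $\epsilon$ along a divisor of degree $n$ form a Beilinson--Drinfeld Grassmannian, which is ind-projective over $A\times X^{(n)}$. By the above, the locus where the Higgs field extends is closed. Let $E$ be the disjoint union of all the finite stages of these loci, for all $n$. Locally on $S$, a fibrewise dense open contains the complement of a relative divisor. So $E\to\Xc$ is an epimorphism. Finally, $E\times_\Xc E$ is the closed locus in $E\times_AE$ where the generic isomorphism between the two torsors extends.
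\end{proof}

Call a map of presheaves of spaces on finite type $A$-schemes a \emph{weak equivalence} if it becomes invertible in the localisation at $\Ab^1$-projections and at maps which are equivalences on all test rings. Weak equivalences are stable under colimits and finite products.

\begin{lemma}\label{lem:contr}
The map $\mathbf{G}_T\to A$ is a weak equivalence.
\end{lemma}

\begin{proof}
Suppose first that $\Xb_*(T)=\Zb[\Wb']$. Then $g\in\mathbf{G}_T(S)$ is a family of rational functions on the $\Wb'$-cover, non-zero on every component of every fibre. For $S$ of finite type, their degrees are bounded. Choose $\phi\in k(X)$ of larger degree. Then $(1-t)g+t\phi$ is non-zero on every component, for every value of $t$. This formula is an $\Ab^1$-homotopy from the inclusion of the image presheaf of $g$ to a constant map. Since $\mathbf{G}_T$ is the filtered union of such images, it is contractible.

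In general, resolve $\Xb_*(T)$ by finite free $\Zb[\Wb']$-modules. We get an exact sequence $\cdots\to T_1\to T_0\to T\to 1$ whose kernels are tori. By Lemma \ref{lem:H1}, the sequence $\mathbf{G}_{T_\bullet}\to\mathbf{G}_T\to1$ is exact on test rings. By the Dold--Kan correspondence, $\mathbf{G}_T$ is thus weakly equivalent to a geometric realisation of finite products of the contractible $\mathbf{G}_{T_n}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bc}]
For $g\colon S\to A$ of finite type, put
\[
N(S)=g_!\omega_S,\qquad F(S)=i^!\cone\big(N(S\times_AZ)\to N(S)\big).
\]
These functors are covariant and $\Ab^1$-invariant, and we extend them to presheaves by colimits. The object $F(S)$ is the cone of the base change map for $g$, so it vanishes if $g$ is proper.

The functors satisfy \v{C}ech codescent for \'etale covers. They also satisfy it for proper surjections: this can be tested by $!$-restriction to strata, over which such a map has a section up to finite \'etale covers and universal homeomorphisms. Hence they are cosheaves for the h-topology.

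Moreover, the objects $F(S)$ are uniformly connective for a non-degenerate t-structure. For $\Lambda$ of positive characteristic we use the standard one: $N(S)$ lies in degrees $\le0$, and $i^!$ has finite cohomological dimension. In characteristic zero we use the homotopy t-structure of Bondarko--D\'eglise \cite{BD}, for which $g^!$ is t-exact and $g_!$ is right t-exact. Cosheaves with truncated values invert $\infty$-connective maps. Applying this to all truncations of $F$, we see that $F$ inverts weak equivalences.

Lemma \ref{lem:charts} gives $F(\Xc)=0$. By Lemma \ref{lem:H1}, the map $\Xc\to\Mb_G$ is essentially surjective on test rings. Its \v{C}ech nerve has terms $\Xc\times_A\mathbf{G}_J^n$, on which $F$ vanishes by Lemma \ref{lem:contr}. Hence $F(\Mb_G)=0$, which is the assertion for $\Mb_G$.

Finally, $!$-push-forward along the locally trivial map $M_G\to\Mb_G$ commutes with $i^!$ on $\omega$. It sends $\omega$ to a finite extension of twists and shifts of $\omega$. This gives the assertion for $M_G$.
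\end{proof}

\section{The proof of Geometric Stabilisation}\label{sec:proof}

\subsection{The endoscopic correspondence}

The following construction extends Ng\^o's correspondence, recorded in \cite[Appendix A]{Yun}, to our setting.

\begin{construction}\label{con:W}
Over $\Ac_H$, let $\tau$ be the $P_H$-torsor of isomorphisms $M_H^\reg\simeq M_G^\reg\times^{P}P_H$. Put $M_H^\tau=\tau\times^{P_H}M_H$ and $\Mb^\tau_H=[M_H^\tau/\Tb]$. There is a canonical smooth $P$-equivariant surjection $\nu^*M_G^\reg\to M_H^{\tau,\reg}$. Let $W$ be the normalisation of the closure of its graph. It has $P$-equivariant projections
\[
M_H^\tau\xleftarrow{\ \pi_H\ }W\xrightarrow{\ \pi_G\ }M_G .
\]
\end{construction}

\'Etale-locally on $\Ac_H$, we trivialise $\tau$ and choose a regular section $\epsilon_G$, with image $\epsilon_H$. These identify Higgs bundles on $U$, for either group, with $J$-torsors.

\begin{lemma}\label{lem:W}
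The maps $\pi_G$ and $\pi_H$ are proper, and $\pi_G^{-1}(M_G^\reg)=\nu^*M_G^\reg$. The two framed $J$-torsors on $U_W$ are $P$-equivariantly isomorphic.
\end{lemma}

\begin{proof}
We may assume $k=\bar k$. Let $\Oo$ be a discrete valuation ring over $\Ac$, and consider two framed $J$-torsors on $U_\Oo$. We claim that a framed isomorphism over the generic fibre extends to $U_\Oo$. Indeed, \'etale-locally at the closed point of $\infty$ it is a tuple of units on the generic fibre. Each of them is a unit times a power of the uniformiser, and the framing forces the exponents to vanish. So the isomorphism is regular in codimension one, hence everywhere.

By Hartogs' theorem, the claim implies that $M_G$ and $M_H$ are separated over their bases. The graph is therefore closed over $M^\reg_G$, which identifies $\pi_G^{-1}(M_G^\reg)$. On the graph the two torsors are tautologically isomorphic. The claim extends this isomorphism over the codimension one points of the normal space $W$, and thus to $U_W$. Equivariance follows by density.

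For properness, let $\Vc$ be a test ring and $(x_G,x_H)$ a $K$-point of the graph, such that $x_H$ extends to $\Vc$. By Lemma \ref{lem:H1} the extension is generically isomorphic to $\epsilon_H$. This makes $x_G$ a $K$-point of $\Xc$, which extends to $\Vc$ by Lemma \ref{lem:charts}. The isomorphism between the two $J$-torsors is then defined on $U_K$ and over $\Oo_\xi$. By Gauss's lemma it is defined on $U_\Vc$, so the framing of $x_G$ extends as well. The same argument works with $G$ and $H$ exchanged.

The graph is dense in $W$ and of finite type over either factor. We have shown that its quasi-compact Zariski--Riemann space over an affine chart of that factor maps onto the corresponding part of $W$. So both projections are of finite type, and they are proper by the valuative criterion.
\end{proof}

\begin{construction}\label{con:Psi}
Put $\Zc_G=[M_G/P]$, $\Wc=[W/P]$ and $\Zc_H=[M_H^\tau/P]$. Their dimensions are $\dim\Ac$, $\dim\Ac-r$ and $\dim\Ac-2r$, and the stacks $\Zc_G$ and $\Zc_H$ are smooth. The unit of adjunction and the fundamental class of $\Wc$ give
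\begin{equation}\label{eq:corr}
\one_{\Zc_H}\to\pi_{H,!}\one_{\Wc},\qquad \pi_{G,!}\one_\Wc\to\one_{\Zc_G}\{r\}.
\end{equation}
Let $N_H$ and $N_G$ be the $!$-push-forwards of $\one_{\Zc_H}$ and $\one_{\Zc_G}$ to the classifying stack $B_\Ac P$. Pushing \eqref{eq:corr} forward and composing, we obtain
\[
\Psi\colon N_H\{-r\}\to N_G\qquad\text{in }\DM(B_\Ac P,\Zb).
\]
Through $\Xb\to P$ we regard $C=\cone(\Psi)$ as an $R$-module in $\DM(\Ac,\Zb)$.
\end{construction}

\subsection{The localisation theorem}

\begin{theorem}\label{thm:main}
The motive $C[\Delta^{-1}]$ vanishes at every point of $\Ac$ which specialises to a point of $\Ac_H$. In particular, $\nu^*\Psi$ becomes an isomorphism after inverting $\Delta$.
\end{theorem}

\begin{proof}
\emph{Step 1: the induction.} We may assume $k=\bar k$ and replace $\Ac$ by an affine \'etale chart. The residue fields of the noetherian ring $R[\Delta^{-1}]$ generate its derived category as a localising subcategory \cite{Neeman}. It thus suffices to treat $C_\kappa=C\otimes_R\Lambda$ for a homomorphism $\kappa\colon R\to\Lambda$ to a field with $\kappa(\Delta)\neq0$. We take coefficients in $\Lambda$ from now on, and may assume that its characteristic $\ell$ is zero or different from $p$.

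Let $\eta$ be a point which specialises to $\Ac_H$, and let $a\colon\Spec K\to\eta$ be an algebraic closure. We prove $a^*C_\kappa=0$ by induction on the codimension $c$ of $\eta$. By Lemma \ref{lem:nak}(a) we may assume that $\kappa$ factors through $\pi_0(P_a)$. Then $\eta\in\Ac_H$ by Lemma \ref{lem:spec}.

Let $i\colon Z\to\Ac$ be the closure of $\eta$. By induction, $C_\kappa$ vanishes on the punctured local scheme at $\eta$. So the natural map
\begin{equation}\label{eq:clean}
a^*i^!C_\kappa\to a^*i^*C_\kappa
\end{equation}
is an isomorphism.

\smallskip
\emph{Step 2: descent to affine Springer fibres.} Let $\Sigma$ be the support of the $G$-discriminant of $a$, and put $\delta=\delta(a)$. We apply Proposition \ref{prop:facts}(d) with the base points $\epsilon_G$ and $\epsilon_H$. Since $P_a\to P_{H,a}$ and $Q\to Q_H$ have the same kernel, we obtain universal homeomorphisms
\[
[Y_G/Q]\to\Zc_{G,a},\qquad [Y_H/Q]\to\Zc_{H,a}.
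\]
Here $\dim Y_G=\dim Q=\delta$ and $\dim Y_H=\delta-r$. We replace $\Zc_{G,a}$ and $\Zc_{H,a}$ by these quotients, and $\Wc_a$ by its reduced base change. This does not affect any motives.

The two resulting maps $\Wc_a\to BQ$ are isomorphic over $BP_a$. Indeed, the fibre of $e\colon BQ\to BP_a$ is $[P_a/Q]$. Over a reduced base, isomorphisms in this stack are the same as isomorphisms of framed $J$-torsors on $U_a$, so Lemma \ref{lem:W} applies.

For $?\in\{!,*\}$, the functor $a^*i^?$ commutes with proper push-forward. We apply it to the two maps \eqref{eq:corr}, push forward to $BQ$ with compact supports, and compose. Let $C^?\in\DM(BQ,\Lambda)$ be the cone of the composite, twisted by $\{-r\}$. The transformation $i^!\to i^*$ induces a map $\iota\colon C^!\to C^*$.

We have $e_!C^*=a^*i^*C$ by base change, and $e_!C^!=a^*i^!C$ by Proposition \ref{prop:bc} and the smoothness of $M_G$ and $M_H$. Hence \eqref{eq:clean} says that $e_!\cone(\iota)\otimes_\Xb\kappa=0$. By Lemma \ref{lem:nak}(b), also $e_!\cone(\iota)\otimes_{P_a}\kappa=0$.

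As $e$ is smooth, $e_!$ is induction from $Q$ to $P_a$ up to a twist. Therefore
\begin{equation}\label{eq:ind}
e_!N\otimes_{P_a}\kappa=0\iff N\otimes_Q\kappa=0\qquad\text{for }N\in\DM(BQ,\Lambda).
\end{equation}
The map $Q(K)\to\pi_0(Q)$ splits, because $Q^\circ(K)$ is divisible by the order of the torsion of $\pi_0(Q)$. Write $Q=Q^\circ\times\Gamma\times F$. Here $F$ is the $\ell$-primary torsion of $\pi_0(Q)$, and is trivial if $\ell=0$. By \eqref{eq:ind} and Lemma \ref{lem:nak}(b), the map $\iota\otimes_\Gamma\kappa$ is an isomorphism. Put
\[
L=C^!\otimes_\Gamma\kappa\simeq C^*\otimes_\Gamma\kappa .
\]
The same equivalences, applied to $C^*$, show that it suffices to prove $L=0$.

By Proposition \ref{prop:facts}(c), the group $\Gamma$ permutes the irreducible components of $Y_G$ and of $Y_H$ with finite stabilisers and finitely many orbits. So $\bar Y_G=[Y_G/\Gamma]$ and $\bar Y_H=[Y_H/\Gamma]$ are proper Deligne--Mumford stacks, whose stabilisers have order invertible in $\Lambda$. Taking $\kappa$-coinvariants amounts to twisting by a rank one local system $\Lc$ on these stacks.

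By smoothness, $a^*i^!\one$ equals $\omega\{-c\}$ on $\Zc_{G,a}$, and $\omega\{2r-c\}$ on $\Zc_{H,a}$. We arrive at two descriptions of $L$:
\begin{align}
L&\simeq\cone\big(R\Gamma(\bar Y_H,\Lc)\{-r\}\to R\Gamma(\bar Y_G,\Lc)\big),\label{eq:star}\\
L\{c+\delta\}&\simeq\cone\big(R\Gamma(\bar Y_H,\omega\otimes\Lc)\{r\}\xrightarrow{\ u\ } R\Gamma(\bar Y_G,\omega\otimes\Lc)\big).\label{eq:shriek}
\end{align}
Recall that $c\geq\delta$ by Proposition \ref{prop:delta}.

\smallskip
\emph{Step 3: the case $c>\delta$.} Let $\ell>0$. Then \eqref{eq:star} places $L$ in degrees $\le2\delta$, and \eqref{eq:shriek} places it in degrees $\geq2c-1$. Hence $L=0$.

Let $\ell=0$. We stratify $\bar Y_G$ and $\bar Y_H$ by finite quotients of smooth subvarieties of $Y_G$ and $Y_H$, on which $\Lc$ is trivial. Then \eqref{eq:shriek} gives $L\{c+\delta\}\in\DM_{\le\delta}$. By duality on the proper stacks $\bar Y_G$ and $\bar Y_H$, formula \eqref{eq:star} shows that $L\{\delta\}$ is effective. Lemma \ref{lem:slice} gives $L=0$.

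\smallskip
\emph{Step 4: the case $c=\delta$.} By Proposition \ref{prop:delta}, each $v\in\Sigma$ is of one of two types.
\begin{itemize}
\item If $d_v=1$, then $\delta_v=0$. The resultant does not vanish at $v$, since its square divides the discriminant. So $Y_{G,v}=Q_v=Q_{H,v}=Y_{H,v}$ is discrete.
\item If $w_v=1$, then $\pi_0(Q_v)=\pi_0(Q_{H,v})=\Xb$. The torus $\Tb\to Q_v$ acts on $Y_{G,v}$ and on $Y_{H,v}$, in both cases with fixed locus $\Tb(F_v)/\Tb(\Oo_v)=\Xb$.
\end{itemize}
In particular $\pi_0(Q)=\pi_0(Q_H)$.

By \eqref{eq:top}, applying $\Hom(\one\{\delta\},-)$ to $u$ gives a map
\[
u_{\mathrm{top}}\colon H^0(\bar Y^\reg_H,\Lc)\to H^0(\bar Y_G^\reg,\Lc),
\]
which can be computed over the regular locus of $\Zc_G$. By Lemma \ref{lem:W}, over this locus $\pi_G$ is the embedding of a smooth closed substack, and $\pi_H$ is smooth. So there the two maps \eqref{eq:corr} are smooth pullback and the Gysin map. Up to the purity isomorphism, $u_{\mathrm{top}}$ is therefore pullback along $[Q/\Gamma]\to[Q_H/\Gamma]$. It is bijective, because $\pi_0(Q)=\pi_0(Q_H)$.

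If $\ell=0$, we deduce $\RHom(\one\{\delta\},L\{2\delta\})=0$. As in Step 3, $L\{2\delta\}$ lies in $\DM_{\le\delta}$ and $L\{\delta\}$ is effective. Hence $L=0$ by Lemma \ref{lem:slice}.

If $\ell>0$, we deduce from \eqref{eq:shriek} that $L$ lies in degrees $\geq2\delta$. By \eqref{eq:star} it is concentrated in degree $2\delta$, so it suffices to show that its Euler characteristic is zero. The torus $\prod_{v\in\Sigma,\,w_v=1}\Tb$ acts on $\bar Y_G$ and $\bar Y_H$, and $\Lc$ is equivariant. The Euler characteristics of the two terms in \eqref{eq:star} can thus be computed on the fixed loci. By the description above, both fixed loci are the finite set $\pi_0(Q)/\Gamma$. Hence $L=0$.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
We pull $\Psi$ back along $\wA_H\to\Ac_H$, restrict the equivariance to $\Tb\times\Xb$, and apply $!$-push-forward along $B\Tb\to\Spec k$. Since $\Mb_G=[M_G/\Tb]$ and $\Mb_H^\tau=[M_H^\tau/\Tb]$, this yields the required morphism. All three operations commute with colimits, and hence with inverting $\Delta$. We conclude by Theorem \ref{thm:main}. If $D$ has a square root, the Kostant sections for $G$ and $H$ identify $\Mb_H^\tau$ with $\Mb_H$.
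\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kappa}]
As $\kappa(\Delta)\neq0$, the $\ell$-adic realisation of Theorem \ref{thm:intro} gives a Galois-equivariant isomorphism
\[
H^*_c(\Mb_{G,a,\bar k})_\kappa\simeq H_c^{*-2r}(\Mb^\tau_{H,a,\bar k})_\kappa(-r).
\]
The twist is trivial over $\bar k$, and over $k$ if $D$ has a square root.

The character $\kappa$ kills the coroots of $H$ and is fixed by the monodromy of $\rho_H$. It can therefore be evaluated on the degree of an $H$-torsor, which gives a Galois-invariant locally constant function on $\Mb_{H,a,\bar k}$. Multiplication by this function twists the action of $\Xb$ by $\kappa$, and so identifies the $\kappa$-part with the stable part.

Finally, let $k$ be finite and $a$ anisotropic. Then $\kappa$ has finite order. The Frobenius of $\Mb^\tau_{H,a}$ differs from that of $\Mb_{H,a}$ by a point of $P_{H,a}$. On cohomology this point acts like some $\lambda\in\Xb$, by Proposition \ref{prop:facts}(b) and homotopy invariance. This operator commutes with Frobenius, and its only eigenvalue on the $\kappa$-part is the root of unity $\kappa(\lambda)$. Taking traces gives the last assertion.
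\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:GKM}]
Take $X=\mathbb{P}^1$. Gluing the cameral cover of $\gamma$ at $0$ to the trivial cover of $X\setminus\{0\}$ gives a point $a\in\Ac_H(k)$. Both $Q$ and $P_a$ are extensions of $\Xb$ by $\Tb(\Oo_0)/J(\Oo_0)$, and $Q\to P_a$ is an isomorphism. So $M_{G,a}$ is universally homeomorphic to $Y_{G,\gamma}$, and likewise for $H$. Hecke modification at $\infty$ corresponds to lattice translation, up to $\lambda\mapsto-\lambda$, which changes $\Delta$ by a unit.

By Theorem \ref{thm:main}, the costalk of $C[\Delta^{-1}]$ at $a$ vanishes. By Proposition \ref{prop:bc}, the costalk of $\Psi$ is a twist of a morphism $\mot(Y_{H,\gamma})\{r\}\to\mot(Y_{G,\gamma})$. Here the proposition applies with integral coefficients, since it holds over all prime fields. The corollary follows by realisation.
\end{proof}

\end{document}
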